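\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\QQ}{\mathfrak{Q}}
\newcommand{\vp}{\varphi}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Algebraic approximation along a valuation]{Algebraic approximation along a valuation and local uniformization of quasi-excellent rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension and characteristic, the logarithmic form of local uniformization for quasi-excellent local domains is equivalent to its special case for rings essentially of finite type over a field or a Cohen ring. We also prove that plain local uniformization of the latter rings uniformizes every valuation of a quasi-excellent local domain inside its henselization. For residually algebraic valuations of rank one over a perfect field, the henselization is not needed.
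\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:intro}

A recurring problem in the theory of singularities is to deduce statements about formal, analytic or arithmetic objects from their algebraic counterparts. We treat this problem for local uniformization. Let $R$ be a Noetherian local domain, and let $V$ be a valuation ring of its fraction field which dominates $R$. A \emph{model} of $(R,V)$, with \emph{denominator} $s$, is a local ring
\[
B=R[a_1/s,\dots,a_m/s]_{\mathfrak q}\,,\qquad s,a_i\in R,\quad a_i/s\in V,
\]
where $\mathfrak q$ is the centre of $V$. The pair $(R,V)$ admits \emph{local uniformization} when it has a regular model. It admits \emph{logarithmic uniformization} when, for every non-zero $g\in R$, it has a regular model with a denominator $s$ such that $gs$ is a unit times a monomial in regular parameters. This is the local form of resolution with normal crossing exceptional divisor. It follows from local uniformization combined with embedded resolution of divisors in regular schemes.

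Both properties are expected whenever $R$ is quasi-excellent, as local forms of Grothendieck's resolution problem \cite[7.9.6]{EGA}. They hold in residue characteristic zero, by Zariski \cite{Za}, Hironaka \cite{Hi} and Temkin \cite{Te}, and in dimension at most three, by Cossart and Piltant \cite{CP2} together with \cite{CJS}. Call a local ring \emph{algebraic} if it is essentially of finite type over a field or over a Cohen ring (a complete discrete valuation ring of characteristic zero whose maximal ideal is generated by a prime number). The question we consider is whether the quasi-excellent case follows from the algebraic one. In characteristic zero, Temkin \cite{Te} obtained such a reduction for global resolution. We know of no earlier reduction in positive or mixed characteristic. Already in dimension three, the passage from varieties \cite{CP1} to quasi-excellent schemes \cite{CP2} required a new proof.

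Our first result answers the question for logarithmic uniformization: if it holds for algebraic local domains of dimension at most $n$, then it holds for all quasi-excellent local domains of dimension at most $n$ (Theorem~\ref{thm:log}). There is no restriction on the characteristic, the residue field or the valuation.

We then assume only plain local uniformization of algebraic rings, which gives no control of the exceptional locus. Theorem~\ref{thm:hensel} shows that every valuation of a quasi-excellent local domain is then uniformized by a regular subring of its henselization. Theorem~\ref{thm:Zar} produces a regular model of $R$ itself, when the valuation has rank one and its residue field is algebraic over a perfect subfield of $R$. We do not know how to remove the henselization in the remaining cases. These three theorems are reductions: we do not prove local uniformization of algebraic rings.
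\medskip

The obstacle to any such reduction is that non-isolated singularities need not be algebraic, as Whitney's example shows \cite{Wh}. Our main tool, Theorem~\ref{thm:alg}, is unconditional. It says that along a valuation of rank one this obstacle disappears after one blowing-up: some model of $R$ has the same completion as an algebraic ring. The proof is a Newton iteration of the kind used by Artin \cite{Ar} and Elkik \cite{El}, and the idea of algebraizing only after a blowing-up is taken from \cite{Te}. We also use the prime ideal of elements of infinite value in $\wh R$ (see \cite{HOST}), descent from the completion in the spirit of \cite{CP2}, and the reduction to rank one of Novacoski and Spivakovsky \cite{NS}, which we prove in the forms we need.
\medskip

Sections~\ref{sec:models} and~\ref{sec:primary} collect the properties of models, and show that in rank one logarithmic uniformization depends only on the completion. Section~\ref{sec:tools} contains two quoted theorems and a perturbation lemma. The algebraization theorem is proved in Section~\ref{sec:alg}, and the three reductions in Sections~\ref{sec:log}, \ref{sec:hensel} and~\ref{sec:Zar}.

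%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Valued local rings, models, and monomials}
\label{sec:models}

Local rings other than valuation rings are Noetherian. We write $\mm_A$, $\kappa(A)$ and $\wh A$ for the maximal ideal, the residue field and the completion of $A$.

We must allow zero-divisors and infinite values. A \emph{valued local ring} is a local ring $A$ with a local homomorphism $\vp:A\to W$ to a valuation ring. We write $v(a)$ for the value of $\vp(a)$, so that $v=\infty$ on $\ker\vp$, and $v(J)$ for the least value on an ideal $J$. Homomorphisms of valued local rings are local and commute with the maps to $W$.

Let $v(J)<\infty$, and choose $s\in J$ with $v(s)=v(J)$. Then $\vp$ extends to the subring $A[J/s]$ of $A[1/s]$. The localization $B$ of $A[J/s]$ at the preimage of $\mm_W$ is the \emph{model of $A$ along $J$}, and $s$ is a \emph{denominator} of $B$. It is a valued local ring. It does not depend on the choice of $s$, being the local ring of the blowing-up of $J$ at the centre of $W$. We have $JB=sB$, and $s$ is not a zero-divisor in $B$.

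\begin{remark}
\label{rem:models}
Let $B$ be the model of $A$ along $J$, with denominator $s$.
\begin{itemize}
\item[(1)] A model $B'$ of $B$ with denominator $t$ is a model of $A$, with a denominator equal in $B'$ to a unit times $s^mt$, for some $m$. Indeed, after multiplication by a unit of $B$ and a power of $s$, the element $t$ and the numerators defining $B'$ come from $A$.
\item[(2)] If $A\to A'$ is a flat homomorphism of valued local rings, then $A'[J/s]=A[J/s]\otimes_AA'$. So the model of $A'$ along $JA'$ is a localization of $B\otimes_AA'$.
\item[(3)] We have $\dim B\leq\dim A-\operatorname{trdeg}_{\kappa(A)}\kappa(B)$, with equality if $\wh A$ is equidimensional. This is the dimension formula \cite[Thms.\,15.5, 15.6, 31.6]{Mat}, since the minimal primes of $B$ lie over minimal primes of $A$.
\end{itemize}
\end{remark}

A \emph{monomial} in a regular local ring is an element $uz^\alpha$, where $u$ is a unit and $z$ is a regular system of parameters. By unique factorization, a divisor of a power of a monomial is a monomial in the same parameters.

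\begin{definition}
A valued local ring $A$ admits \emph{logarithmic uniformization} if, for every $g\in A$ with $v(g)<\infty$, it has a regular model with a denominator $s$ such that $gs$ is a monomial.
\end{definition}

The next lemma is classical (cf.\ \cite{Za, Sp}). We include a proof in order to keep track of denominators.

\begin{lemma}
\label{lem:Perron}
Let $B$ be a regular valued local ring, and let $\mu,\mu_1,\dots,\mu_l$ be monomials in a regular system of parameters $z$, with $v(\mu)<\infty$ and $v(\mu)\leq v(\mu_i)$ for all $i$. Then $B$ has a regular model in which $\mu$ divides every $\mu_i$, the $z_j$ are monomials in one regular system of parameters, and a denominator divides a power of $\mu$.
\end{lemma}

\begin{proof}
By Remark~\ref{rem:models}(1), we may assume that $l=1$. Let $\mu/\mu_1$ be a unit times $z^\gamma$, and suppose that $\gamma$ has entries of both signs. Choose $i,j$ with $\gamma_i=\max\gamma$ and $\gamma_j=\min\gamma$. Then $z_i$ divides $\mu$, so the model along $(z_i,z_j)$ is defined, and its denominator divides $\mu$.

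Write $\{i,j\}=\{a,b\}$ with $v(z_a)\leq v(z_b)$. The model is a localization of $B[T]/(z_aT-z_b)$, and its quotient by the $z_c$ with $c\neq b$ is a localization of $\kappa(B)[T]$. Hence it is regular, and these $z_c$ are part of a regular system of parameters. The element $z_b/z_a$ either completes this system or is a unit. Thus $\gamma_a$ is replaced by $\gamma_i+\gamma_j$, while $\gamma_b$ is kept, deleted, or replaced by $0$. The new entries lie strictly between $\min\gamma$ and $\max\gamma$. So the pair formed by $\max\gamma-\min\gamma$ and the number of extremal entries drops lexicographically.

After finitely many steps one of $\mu,\mu_1$ divides the other. If $\mu_1$ divides $\mu$, the quotient has value zero and is a unit.
\end{proof}

The following is a variant of the lifting step in \cite{NS}.

\begin{lemma}
\label{lem:lift}
Let $A$ be a valued local ring, let $\pp=\ker\vp$, and suppose that $A_\pp$ is regular. Let $y_1,\dots,y_c\in\pp$ form a regular system of parameters of $A_\pp$, and let $h\in A\setminus\pp$ satisfy $h\pp\subset(y)$. Let $\bar B$ be a regular model of $A/\pp$, whose denominator is the class of $s\in A$, and set $t=hs$. Then $A$ has a regular model $B$ such that:
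\begin{itemize}
\item[(i)] A power of $t$ is a denominator of $B$.
\item[(ii)] The kernel of $B\to W$ is generated by part of a regular system of parameters, and the quotient by it is $\bar B$.
\item[(iii)] If the class of $t$ is a monomial in $\bar B$, then $ty_1\cdots y_c$ is a monomial in $B$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar B$ be obtained by adjoining the classes of $a_1/s,\dots,a_l/s$. Let $C_1$ be the $A$-subalgebra of $A[1/t]$ generated by these fractions, and let $\pp_1$ be the kernel of $C_1\to W$. As $\pp A[1/t]=(y)A[1/t]$, there is $m\geq1$ with $t^{m-1}\pp_1\subset(y)C_1$. Set $y'_j=y_j/t^m$ and $C_2=C_1[y']\subset A[1/t]$. Then
\begin{equation}
\label{eq:lift}
\pp_1\subset t\cdot(y')C_2\,.
\end{equation}
Since $C_2=C_1+(y')C_2$, the kernel of $C_2\to W$ is $(y')C_2$. Let $B$ be the localization of $C_2$ at the preimage of $\mm_W$. It is a model with denominator $t^m$, and $B/(y')=\bar B$, $B_{(y')}=A_\pp$. Hence $\dim B\geq c+\dim\bar B$, while $\mm_B$ is generated by $y'$ and any lifts of regular parameters of $\bar B$. This proves regularity, (i) and (ii).

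In case (iii), choose lifts $u,z$ in the localization of $C_1$ such that $t-uz^\alpha\in\pp_1B$. By \eqref{eq:lift}, $uz^\alpha$ is a unit times $t$. Finally, $y_j=t^my'_j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Primary models and completion}
\label{sec:primary}

We call a valued local ring $A$ \emph{real} when $W$ is complete of rank one and $v(\mm_A)<\infty$. Since $v(\mm_A)>0$, the map $\vp$ then extends uniquely to $\wh A$, which is again real. If $V$ has rank one and dominates $R$, we regard $R$ as a real valued local ring, with $W$ the completion of $V$.

A model is \emph{primary} when it is the model along an ideal containing a power of $\mm_A$.

\begin{lemma}
\label{lem:primary}
Let $A$ be a real valued local ring.
\begin{itemize}
\item[(i)] A model $B$ with denominator $s$ is primary if $\mm_A^NB\subset sB$ for some $N$.
\item[(ii)] Let $\wh A\cong\wh{A'}$ be an isomorphism of real valued local rings. For every primary model $B$ of $A$, it extends to an isomorphism $\wh B\cong\wh{B'}$ of valued local rings, where $B'$ is a primary model of $A'$.
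\end{itemize}
\end{lemma}

\begin{proof}
(i) If $B$ is the model along $J$, then it is also the model along $J+\mm_A^N$, because the new fractions already lie in $B$.

(ii) Let $B$ be the model along $J\supset\mm_A^N$. By Remark~\ref{rem:models}(2), the map $A[J/s]\to\wh A[J/s]$ is an isomorphism modulo every power of $\mm_A$. So $B$ has the same completion as the model of $\wh A$ along $J\wh A$. The ideal $J\wh A$ is open, hence extended from an open ideal $J'$ of $A'$. The same argument applies to the model $B'$ along $J'$.
\end{proof}

\begin{proposition}
\label{prop:completion}
Let $A$ and $A'$ be real valued local rings whose completions are isomorphic as valued local rings. If $A$ admits logarithmic uniformization, then so does $A'$.
\end{proposition}

\begin{proof}
Let $g'\in A'$ have finite value. After multiplying it by an element of $\mm_{A'}$ of finite value, we may assume that $g'\in\mm_{A'}$. Choose $N$ with $Nv(\mm_A)>v(g')$, and $g\in A$ with $g-g'\in\mm_A^N\wh A$. Then $v(g)=v(g')$. Choose generators $x_1,\dots,x_l$ of $\mm_A$ of finite value; this is possible by adding a generator of finite value to each of those in $\ker\vp$.

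Take a regular model of $A$, with denominator $s$, in which $gx_1\cdots x_ls$ is a monomial. Apply Lemma~\ref{lem:Perron} first to $\mu=g$ and the products of $N$ of the $x_i$. Apply it next to $\mu=gs$ and the products of $M$ of the $x_i$, where $Mv(\mm_A)\geq v(gs)$. We obtain a regular model $B$ of $A$ in which $g$ is a monomial, a denominator divides a power of $gs$, and
\[
\mm_A^NB\subset g\,\mm_B\,,\qquad \mm_A^MB\subset gsB\,.
\]
By Lemma~\ref{lem:primary}, $B$ is primary, and $\wh B\cong\wh{B'}$ for a primary model $B'$ of $A'$. The ring $B'$ is regular, and its denominator divides a power of $g'$. In $\wh{B'}$ the element $g'$ is a unit times $g$, hence a monomial $uz^\alpha$.

Choose $L\geq2$ with $Lv(\mm_{B'})>v(g')$, and elements $u',z'_i$ of $B'$ congruent to $u,z_i$ modulo $\mm_{B'}^L\wh{B'}$. Then $z'$ is a regular system of parameters of $B'$. The monomial $\mu=u'z'^\alpha$ satisfies $g'-\mu\in\mm_{B'}^L$ and $v(\mu)=v(g')$. By Lemma~\ref{lem:Perron}, $B'$ has a regular model $B''$ in which $\mu$ is a monomial, $\mm_{B'}^LB''\subset\mu\,\mm_{B''}$, and a denominator divides a power of $\mu$. In $B''$, the element $g'$ is a unit times $\mu$, and a denominator over $A'$ divides a power of $g'$. This is the required model.
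\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Separable normalization and approximation}
\label{sec:tools}

We will use Gabber's refinement of the Cohen structure theorem.

\begin{theorem}[{\cite[Exp.\,VI, Thm.\,2.1.1]{ILO}, see also \cite{KS}}]
\label{thm:CG}
Let $T$ be a complete local domain of characteristic $p>0$. Then $T$ has a coefficient field $k$ and a system of parameters $x_1,\dots,x_e$ such that $T$ is finite over $k[[x_1,\dots,x_e]]$ and the extension of fraction fields is separable.
\end{theorem}

The general form of Artin's approximation theorem is due to Popescu. It applies to the henselization of a quasi-excellent local ring, which is again quasi-excellent \cite[18.7]{EGA}.

\begin{theorem}[{\cite{Po}}]
\label{thm:Artin}
Let $S$ be a quasi-excellent henselian local ring. For every $N$, every solution in $\wh S$ of a finite system of polynomial equations over $S$ is congruent modulo $\mm_S^N\wh S$ to a solution in $S$.
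\end{theorem}

Maps from a chart of a blowing-up of affine space can be perturbed without solving any equations.

\begin{lemma}
\label{lem:perturb}
Let $\Lambda$ be a Noetherian domain, let $s,a_1,\dots,a_l\in\Lambda[X]=\Lambda[X_1,\dots,X_m]$, $s\neq0$, and let $D$ be the localization of $\Lambda[X][a_1/s,\dots,a_l/s]$ at a prime ideal. Let $\psi:D\to E$ be a local homomorphism such that $\psi(s)$ is not a zero-divisor, and let $\varepsilon_1,\dots,\varepsilon_m\in\psi(s)\mm_E^2$. Then there is a local homomorphism $\psi':D\to E$, equal to $\psi$ on $\Lambda$, with $\psi'(X_i)=\psi(X_i)+\varepsilon_i$. Moreover, $\psi'\equiv\psi$ modulo $\mm_E^2$, and $\psi'(s)$ is a unit times $\psi(s)$.
\end{lemma}

\begin{proof}
Define $\psi'$ on $\Lambda[X]$ by the given formulas. There it is congruent to $\psi$ modulo $\psi(s)\mm_E^2$. Hence
\[
\psi'(s)\in\psi(s)(1+\mm_E^2)\qquad\text{and}\qquad\psi'(a_i)\in\psi'(s)\bigl(\psi(a_i/s)+\mm_E^2\bigr).
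\]
So the extension $\Lambda[X][1/s]\to E[1/\psi(s)]$ maps $\Lambda[X][a_1/s,\dots,a_l/s]$ into $E$, and is congruent to $\psi$ modulo $\mm_E^2$ on this subring. It therefore extends to $D$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Algebraization along a valuation}
\label{sec:alg}

Let $R$ be a local domain, dominated by a rank one valuation ring $V$ of its fraction field. Let $\Lambda=\kappa(R)$ if $R$ contains a field, and otherwise let $\Lambda$ be a Cohen ring with residue field $\kappa(R)$. Set
\[
H=\ker(\wh R\to W)\,.
\]
Since $H\cap R=0$, the ring $\wh R_H$ is a localization of the generic formal fibre of $R$. In particular, it is regular when $R$ is quasi-excellent.

\begin{theorem}
\label{thm:alg}
Suppose that $\wh R_H$ is regular. Then there exist a primary model $R_1$ of $R$, a local ring $A$ essentially of finite type over $\Lambda$, and an isomorphism $\wh A\cong\wh{R_1}$, such that $A$ is regular at the kernel $\pp$ of $A\to\wh{R_1}\to W$. The isomorphism is $\Lambda$-linear for a suitable choice of the coefficient ring $\Lambda\to\wh R$.
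\end{theorem}

\begin{proof}
\emph{Step 1: a Jacobian minor of finite value.}
There are a coefficient ring $\Lambda\to\wh R$ and $x_1,\dots,x_e\in\mm_{\wh R}$ such that the map $Q=\Lambda[[X_1,\dots,X_e]]\to\wh R/H$, $X_i\mapsto x_i$, is finite, injective, and separable on fraction fields. If $R$ has characteristic zero, then so does $\wh R/H\supset R$, and this is Cohen's theorem. In characteristic $p$, apply Theorem~\ref{thm:CG} to $\wh R/H$. Its coefficient field lifts to $\wh R$, because every field of characteristic $p$ is formally smooth over $\mathbb F_p$ and $\wh R$ is $H$-adically complete.

Add elements $x_{e+1},\dots,x_m$ generating $\mm_{\wh R}$, and write $\wh R=P/I$ with $P=\Lambda[[X_1,\dots,X_m]]$. The preimage $\HH\subset P$ of $H$ has height $m-e$. For $j>e$, let $G_j\in Q[X_j]$ be the minimal polynomial of the class of $x_j$ in $\wh R/H$. Then $G_j\in\HH$ and $\partial G_j/\partial X_j\notin\HH$. So the linear map
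\[
\HH P_\HH/\HH^2P_\HH\longrightarrow\kappa(P_\HH)^m\,,\qquad F\mapsto(\partial F/\partial X_i)_i\,,
\]
has rank at least $m-e$, and is therefore injective.

As $P_\HH/IP_\HH=\wh R_H$ is regular, $IP_\HH$ is generated by elements $f_1,\dots,f_r\in I$ which are part of a regular system of parameters of $P_\HH$. After renumbering the variables, we thus have
\[
\delta=\det(\partial f_i/\partial X_j)_{i,j\leq r}\notin\HH\,.
\]
Choose also $h\in\mm_P\setminus\HH$ with $hI\subset(f)$.
\smallskip

\emph{Step 2: the blowing-up.}
The map $P\to\wh R\to W$ makes $P$ and $P_0=\Lambda[X]_{(\mm_\Lambda,X)}$ real valued local rings, with $\wh{P_0}=P$. Choose $a$ with $av(\mm_P)>v(h\delta)$, and a polynomial $s\in\Lambda[X]$ congruent to $h\delta$ modulo $\mm_P^a$. Then $v(s)=v(h\delta)$. Let $J=(s)+\mm_{P_0}^a$, and let $P_1$ and $P^*$ be the models of $P_0$ and $P$ along $J$ and $JP$. As in Lemma~\ref{lem:primary}, they have a common completion $E$. In $E$, the element $s\in\mm_E$ is not a zero-divisor, and
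\begin{equation}
\label{eq:E}
\mm_P^aE\subset s\,\mm_E\,,\qquad sE=h\delta E\,.
\end{equation}
The model of $\wh R$ along $J\wh R$ is $P^*/(IP^*:s^\infty)$. By Lemma~\ref{lem:primary}, its completion is that of a primary model $R_1$ of $R$. Saturation commutes with flat base change, and $h$ divides $s$ in $E$. Hence
\begin{equation}
\label{eq:R1}
\wh{R_1}=E/((f)E:s^\infty)\,.
\end{equation}

\emph{Step 3: polynomial equations.}
Let $f^0_i\in\Lambda[X]$ be the sum of the terms of $f_i$ of degree at most $4a$. By \eqref{eq:E}, the $f_i-f^0_i$ and their first partial derivatives lie in $s^4E$. Let $M=(\partial f^0_i/\partial X_j)_{i,j\leq r}$ and $\delta_0=\det M$. Then $\delta_0\equiv\delta$ modulo $s^4E$, so $\delta_0$ is a unit times $\delta$ and divides $s$ in $E$. Choose a matrix $M'$ over $E$ with $MM'=s\cdot\mathrm{Id}$.

For $u\in E^r$, let $\varepsilon\in E^m$ be the vector $s^2M'u$ followed by $m-r$ zeros. Taylor's formula gives
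\[
f^0(X+\varepsilon)=f^0+s^3\bigl(u+s\,q(u)\bigr),
\]
where $q$ is an $r$-tuple of polynomials over $E$. Write $f-f^0=s^3w$, with $w\in sE^r$. The map $u\mapsto w-s\,q(u)$ is an $\mm_E$-adic contraction of $E^r$, so it has a fixed point $u\in sE^r$. For this $u$ we have $f^0(X+\varepsilon)=f$, and the entries of $\varepsilon$ lie in $s\,\mm_E^2$.

Apply Lemma~\ref{lem:perturb} to the inclusion $P_1\to E$, and extend the resulting map by continuity. We obtain a $\Lambda$-linear endomorphism $\sigma$ of $E$ such that $\sigma(f^0)=f$, $\sigma(s)E=sE$, and $\sigma$ is the identity modulo $\mm_E^2$. It is surjective because $E$ is complete, hence bijective because $E$ is Noetherian. Set
\[
A=P_1/((f^0)P_1:s^\infty)\,.
\]
By \eqref{eq:R1}, $\sigma$ induces an isomorphism $\wh A\cong\wh{R_1}$.

Finally, $\sigma(s)$ has finite value, and so does its divisor $\sigma(\delta_0)$. Thus $s,\delta_0\notin\pp$, and $A_\pp$ is a local ring of $\Lambda[X][1/s\delta_0]/(f^0)$. The latter ring is smooth over $\Lambda$, hence regular.
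\end{proof}

In what follows, $A$ is valued by the map $A\to\wh{R_1}\to W$. Note that $A/\pp$ is an algebraic local domain, dominated by a valuation ring of rank one, and that
\begin{equation}
\label{eq:dim}
\dim A/\pp\leq\dim A=\dim R_1\leq\dim R\,.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Logarithmic uniformization}
\label{sec:log}

From now on, a \emph{valuation of} a local domain means a valuation ring of its fraction field which dominates it. Algebraic rings are excellent, so the following theorem asserts an equivalence.

\begin{theorem}
\label{thm:log}
Suppose that every rank one valuation of an algebraic local domain of dimension at most $n$ admits logarithmic uniformization. Then every valuation $V$ of a quasi-excellent local domain $R$ of dimension at most $n$ admits logarithmic uniformization.
\end{theorem}

\begin{proof}
The rank of $V$ is finite by Abhyankar's inequality \cite{Ab}, and we argue by induction on it. In rank zero, $R$ is a field.

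Let $V$ have rank one, and take $R_1$, $A$ and $\pp$ from Theorem~\ref{thm:alg}. Given $g\in A\setminus\pp$, choose $y$ and $h$ as in Lemma~\ref{lem:lift}, with $h$ a multiple of $g$. By \eqref{eq:dim} and the hypothesis, $A/\pp$ has a regular model in which the product of $h$ and a denominator is a monomial. By parts (i) and (iii) of that lemma, $A$ admits logarithmic uniformization. So does $R_1$, by Proposition~\ref{prop:completion}. Now let $0\neq g\in R$, and let $s_1$ be a denominator of $R_1$. By Remark~\ref{rem:models}(1), a logarithmic uniformization of $R_1$ for $gs_1$ is one of $R$ for $g$.

Let $V$ have rank at least two, and fix $0\neq g\in R$. Choose a prime $\PP$ of $V$ which is neither zero nor maximal. By induction, $(R_{\PP\cap R},V_\PP)$ has a regular model $B_1$, along an ideal extended from some $J\subset R$, such that $gJB_1$ is generated by a monomial. Let $R_1$ be the model of $(R,V)$ along $J$, with denominator $s_1$, and let $\pp=\PP\cap R_1$. Then $(R_1)_\pp=B_1$. Hence there are $y_1,\dots,y_c\in\pp$ forming a regular system of parameters of $B_1$, and $b,b'\in R_1\setminus\pp$, with
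\begin{equation}
\label{eq:comp}
b'gs_1=b\,y^\alpha\,.
\end{equation}
Choose a multiple $h\in R_1\setminus\pp$ of $b$ with $h\pp\subset(y)$.

Regard $R_1$ as valued by $R_1\to V/\PP$. Its models in this sense are models of $(R_1,V)$, since $\PP V_\PP\subset V$. The valuation induced on $R_1/\pp$ has smaller rank than $V$. By induction, $R_1/\pp$ has a regular model, with denominator the class of some $s\in R_1$, in which the class of $t=hs$ is a monomial. Lemma~\ref{lem:lift} gives a regular model $B$ of $R_1$, with a power of $t$ as denominator, in which $ty_1\cdots y_c$ is a monomial. By \eqref{eq:comp}, $gs_1$ divides a power of this monomial. By Remark~\ref{rem:models}(1), so does a denominator of $B$ over $R$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(1)] If $R$ contains a field, then the hypothesis is used only over fields of the same characteristic. The same applies to Theorem~\ref{thm:hensel}.
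\item[(2)] In rank one, quasi-excellence enters only through the regularity of $\wh R_H$. This condition is necessary. Indeed, if $R$ admits logarithmic uniformization, then $\wh R$ has a regular model by Proposition~\ref{prop:completion}, and $\wh R_H$ is a localization of it. In view of \cite{Hi}, a rank one valuation of an arbitrary Noetherian local domain containing $\mathbb Q$ therefore admits logarithmic uniformization if and only if $\wh R_H$ is regular.
\end{itemize}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniformization in the henselization}
\label{sec:hensel}

An arbitrary regular model need not be primary, so Lemma~\ref{lem:primary} does not carry it across an isomorphism of completions. We approximate it instead, together with the relations among its generators. Let $V^h$ denote the henselization of $V$. It is a valuation ring with the same value group and residue field as $V$, and it embeds in every henselian valuation ring dominating $V$.

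\begin{theorem}
\label{thm:hensel}
Suppose that every rank one valuation of an algebraic local domain of dimension at most $n$ admits local uniformization. Let $V$ be a valuation of a quasi-excellent local domain $R$ of dimension at most $n$. Then there is a regular local subring of $V^h$, dominated by $V^h$ and essentially of finite type over $R$.
\end{theorem}

\begin{proof}
We use induction on the rank, the case of rank zero being trivial.
\smallskip

\emph{Rank one.}
The normalization of $R$ is finite, so we may assume that $R$ is normal. Then $\wh R$ is a domain. Hence $R$ is universally catenary, and all its models have equidimensional completions \cite[Thms.\,31.6, 31.7]{Mat}. Take $R_1$, $A$ and $\pp$ from Theorem~\ref{thm:alg}, and let $S$ be the henselization of $R_1$, so that $\wh S=\wh{R_1}\cong\wh A$. The map $S\to W$ factors through $V^h$.

By the hypothesis and Lemma~\ref{lem:lift}, $A$ has a regular model. The homomorphism $A\to\wh A$ is regular, so by Remark~\ref{rem:models}(2) $\wh S$ has a regular model $B$. Write $B$ as a localization of
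\[
\wh S[a_1/s,\dots,a_m/s]=\wh S[T_1,\dots,T_m]/(F_1,\dots,F_l)\,.
\]
For $e$ large enough, the forms $F^*_j=T_0^eF_j(T/T_0)$ satisfy
\begin{equation}
\label{eq:rel}
F_j^*(s,a_1,\dots,a_m)=0\quad\text{in }\wh S\,,\qquad 1\leq j\leq l\,.
\end{equation}
Regard \eqref{eq:rel} as a polynomial system whose unknowns are $s$, the $a_i$, and the coefficients of the $F_j$. Fix $N\geq2$ with $Nv(\mm_S)>v(s)$. By Theorem~\ref{thm:Artin}, there is a solution $s',a'_i,F'_j$ over $S$, congruent to the given one modulo $\mm_S^N$.

Then $v(s')=v(s)\leq v(a'_i)$, and $a'_i/s'$ and $a_i/s$ have the same residue in $W/\mm_W$. Let $\QQ\subset S[T]$ be the kernel of evaluation at these residues, and let $B'$ be the model of $S$ along $(s',a'_1,\dots,a'_m)$. The rings $B$ and $B'$ have the same residue field, so $\dim B'=\dim B$ by Remark~\ref{rem:models}(3). As $F'_j(a'/s')=0$, there is a surjection
\[
B/\mm_S^2B\;\cong\;S[T]_\QQ/(\mm_S^2,F'_1,\dots,F'_l)\longrightarrow B'/\mm_S^2B'\,.
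\]
So the embedding dimension of $B'$ is at most that of $B$, and $B'$ is regular.

The map $B'\to W$ takes values in $V^h$. Its kernel lies over the zero ideal of $R_1$, and the generic fibre of $B'$ over $R_1$ has dimension zero. The kernel is therefore a minimal prime of the domain $B'$, that is, zero. Finally, $s'$ and the $a'_i$ lie in a local \'etale neighbourhood $S_0\subset S$ of $R_1$. The model $B_0$ of $S_0$ along $(s',a')$ is essentially of finite type over $R$, and $B_0\to B'$ is faithfully flat. Thus $B_0$ is regular and embeds in $V^h$.
\smallskip

\emph{Higher rank.}
Choose a prime $\PP$ of $V^h$ which is neither zero nor maximal. The valuation rings $U=(V^h)_\PP$ and $V^h/\PP$ are henselian and of smaller rank. By induction, $U$ dominates a regular local ring $B_1$ which is a localization of some $R[b_1,\dots,b_l]$. Any $b_i\notin V^h$ is a unit of $U$, hence of $B_1$, and we replace it by its inverse. Let $R_1$ be the localization of $R[b_1,\dots,b_l]$ at the centre of $V^h$, and let $\pp_1=\PP\cap R_1$. Then $(R_1)_{\pp_1}=B_1$. Moreover, $\dim R_1\leq n$, since the extension of fraction fields is algebraic.

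By induction again, $V^h/\PP$ dominates a regular local ring $\bar B$, essentially of finite type over $R_1/\pp_1$, whose fraction field $L$ is finite and separable over $\kappa(B_1)$. Choose a primitive element $\bar\theta\in\bar B$ of $L$, and a monic lift $F\in B_1[T]$ of its minimal polynomial. By Hensel's lemma in $U$, $\bar\theta$ lifts to a root $\theta$ of $F$, and $\theta\in V^h$. The ring $B_1[T]/(F)$ is regular local with residue field $L$. Being a domain integral over $B_1$, it maps isomorphically onto $B_1[\theta]\subset U$.

Let $R_2$ be the localization of $R_1[\theta]$ at the centre of $V^h$, and let $\pp_2=\PP\cap R_2$. Then $(R_2)_{\pp_2}=B_1[\theta]$ is regular, and $\bar B$ is a regular model of $R_2/\pp_2$. Lemma~\ref{lem:lift}, applied to $R_2\to V^h/\PP$, gives a regular model of $R_2$. It is contained in $V^h$ and dominated by it.
\end{proof}

\begin{corollary}
\label{cor:cdh}
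Under the hypothesis of Theorem~\ref{thm:hensel}, let $X$ be a Noetherian quasi-excellent scheme of dimension at most $n$, and let $V'$ be a henselian valuation ring. Then every morphism $\operatorname{Spec}V'\to X$ factors through a regular scheme of finite type over $X$.
\end{corollary}

\begin{proof}
Let $Z\subset X$ be the reduced closure of the image, and let $R$ be its local ring at the image of the closed point. Apply the theorem to the valuation $V=V'\cap\operatorname{Frac}R$, and use the embedding $V^h\to V'$. The regular ring obtained is a local ring of a scheme of finite type over $X$, whose regular locus is open by quasi-excellence.
\end{proof}

For separated $X$, the conclusion says that $X$ is covered by regular schemes in the cdh topology; see \cite{GK}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local uniformization over a perfect field}
\label{sec:Zar}

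In this section we dispense with the henselization for residually algebraic valuations of rank one. Characteristic zero being covered by \cite{Te}, we work in positive characteristic.

\begin{theorem}
\label{thm:Zar}
Suppose that every rank one valuation of a local domain of dimension at most $n$, essentially of finite type over a perfect field of characteristic $p>0$, admits local uniformization. Let $R$ be a quasi-excellent local domain of dimension at most $n$ containing a perfect field $k$ of characteristic $p$. Then every rank one valuation of $R$ whose residue field is algebraic over $k$ admits local uniformization.
\end{theorem}

We use the hypothesis twice. The first use shows that a model of $R$ is flat and unramified over a local ring of a rational variety. The second uniformizes that local ring. Passing to a rational subfield in this way is familiar from the work of Knaf and Kuhlmann on function fields \cite{KK}.

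\subsection{Flat unramified homomorphisms}
\label{subsec:unr}

All local rings below have residue field algebraic over $k$, hence perfect. We call a local homomorphism $D\to B$ \emph{unramified} when $\mm_DB=\mm_B$. Two facts will be used.
\begin{itemize}
\item[(a)] An unramified homomorphism $D\to B$ is flat if and only if $D$ and $B$ have the same Hilbert--Samuel function. Indeed, $\operatorname{gr}D\otimes_{\kappa(D)}\kappa(B)\to\operatorname{gr}B$ is surjective, and it is bijective exactly when $B$ is flat over $D$ \cite[Thm.\,22.3]{Mat}.
\item[(b)] Let $D\to B$ be a flat unramified homomorphism of valued local rings. Let $D'$ and $B'$ be their models along $J\subset D$ and $JB$. Then $D'\to B'$ is flat and unramified. Indeed, by Remark~\ref{rem:models}(2), it is flat and its closed fibre is a local ring of $\kappa(D')\otimes_{\kappa(D)}\kappa(B)$. This local ring is a field, since $\kappa(D')/\kappa(D)$ is finite and separable.
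\end{itemize}

\subsection{A rational chart in the completion}
\label{subsec:chart}

Take $R_1$, $A$ and $\pp$ from Theorem~\ref{thm:alg}. Here $\Lambda=\kappa(R)$ is perfect. So $\wh R$ has a unique coefficient field, it contains $k$, and $\wh A\cong\wh{R_1}$ is $k$-linear.

By the hypothesis and Lemma~\ref{lem:lift}, $A$ has a regular model $B_0$, with denominator $s_0$ and regular parameters $z_1,\dots,z_m$, such that $(z_{d+1},\dots,z_m)$ is the kernel of $B_0\to W$. We have $d\geq1$, because $B_0$ is real. The homomorphism
\[
D_0=k[Z_1,\dots,Z_m]_{(Z)}\longrightarrow B_0\,,\qquad Z_i\mapsto z_i\,,
\]
is flat and unramified, and we give $D_0$ the induced map to $W$.

The domain $B_0/(z_{d+1},\dots,z_m)$ has transcendence degree $d$ over $k$, so it is algebraic over its subring $k[Z_1,\dots,Z_d]$. The class of $s_0$ in it is non-zero, and therefore divides a non-zero $g\in k[Z_1,\dots,Z_d]$. We may assume that $g(0)=0$. Thus $0<v(g)<\infty$, and
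\begin{equation}
\label{eq:g}
g\in s_0B_0+(z_{d+1},\dots,z_m)B_0\,.
\end{equation}
Choose $a$ with $av(\mm_{D_0})\geq v(g)$. Let $D_1$ and $B_1$ be the models of $D_0$ and $B_0$ along $(g,Z_{d+1},\dots,Z_m)+\mm_{D_0}^a$ and its extension. Both have denominator $g$. For $i>d$ we have $z_i\in g\,\mm_{B_1}$, so \eqref{eq:g} shows that $s_0$ divides $g$ in $B_1$. Moreover, $\mm_A^aB_1\subset\mm_{D_0}^aB_1\subset gB_1$. By Remark~\ref{rem:models}(1) and Lemma~\ref{lem:primary}, $B_1$ is a primary model of $A$, and $\wh{B_1}\cong\wh{R_2}$ for a model $R_2$ of $R_1$. By (b), the resulting $k$-homomorphism $D_1\to\wh{R_2}$ is flat and unramified.

\subsection{Approximation of the chart}
\label{subsec:approx}

Choose $b$ with $bv(\mm_{D_1})\geq v(g)$, and let $D_2$ be the model of $D_1$ along $(g)+\mm_{D_1}^b$. The extension of this ideal to $\wh{R_2}$ contains $\mm_{R_2}^b$. By (b) and Lemma~\ref{lem:primary}, we obtain a model $R_3$ of $R_2$ and a flat unramified homomorphism
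\[
\psi:D_2\longrightarrow\wh{R_3}\,,\qquad\text{with}\quad\mm_{R_2}^b\wh{R_3}\subset\psi(g)\wh{R_3}\,.
\]
By Remark~\ref{rem:models}(1), $D_2$ is a localization of $k[Z][a_1/s,\dots,a_l/s]$, where $s,a_i\in k[Z]$ and $s$ is a unit times a power of $g$ in $D_2$. Hence $\mm_{R_2}^N\wh{R_3}\subset\psi(s)\mm_{\wh{R_3}}^2$ for some $N$. By flatness, $\psi(s)$ is not a zero-divisor.

The elements $\psi(Z_i)$ come from $\wh{R_2}$. Choose $z'_i\in R_2$ congruent to them modulo $\mm_{R_2}^N$. By Lemma~\ref{lem:perturb}, $Z_i\mapsto z'_i$ defines a local $k$-homomorphism $\psi':D_2\to\wh{R_3}$, congruent to $\psi$ modulo the square of the maximal ideal. Since $k\subset R$, it maps $k[Z]$ into $R_3$, and
\[
\psi'(a_i)\in R_3\cap\psi'(s)\wh{R_3}=\psi'(s)R_3\,.
\]
As $\psi'(s)$ is not a zero-divisor, $\psi'(D_2)\subset R_3$. By the congruence and Nakayama's lemma, $\psi':D_2\to R_3$ is unramified. By (a) applied to $\psi$, the rings $D_2$ and $R_3$ have the same Hilbert--Samuel function. By (a) again, $\psi'$ is flat.

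\subsection{Proof of Theorem~\ref{thm:Zar}}

The flat local homomorphism $\psi'$ is injective. So the given valuation restricts, through $\psi'$, to a rank one valuation of $D_2$. The ring $D_2$ is essentially of finite type over $k$, and $\dim D_2=\dim R_3\leq n$. By the hypothesis, it has a regular model $D_3$ for this valuation, along some ideal $J$. Let $R_4$ be the model of $R_3$ along $\psi'(J)R_3$. By (b), $D_3\to R_4$ is flat and unramified, so $R_4$ is regular. It is a model of $R$ by Remark~\ref{rem:models}(1).
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{Ab} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem{CJS} V. Cossart, U. Jannsen and S. Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. \textbf{2270}, Springer, 2020.

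\bibitem{CP1} V. Cossart and O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra \textbf{320} (2008), 1051--1082, and \textbf{321} (2009), 1836--1976.

\bibitem{CP2} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

\bibitem{El} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem{GK} O. Gabber and S. Kelly, \emph{Points in algebraic geometry}, J. Pure Appl. Algebra \textbf{219} (2015), 4667--4680.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, parts 2 and 4, Publ. Math. IH\'ES \textbf{24} (1965) and \textbf{32} (1967).

\bibitem{HOST} F.\,J. Herrera Govantes, M.\,A. Olalla Acosta, M. Spivakovsky and B. Teissier, \emph{Extending a valuation centred in a local domain to the formal completion}, Proc. London Math. Soc. (3) \textbf{105} (2012), 571--621.

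\bibitem{Hi} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. (2) \textbf{79} (1964), 109--326.

\bibitem{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem{KK} H. Knaf and F.-V. Kuhlmann, \emph{Every place admits local uniformization in a finite extension of the function field}, Adv. Math. \textbf{221} (2009), 428--453.

\bibitem{KS} K. Kurano and K. Shimomoto, \emph{An elementary proof of Cohen--Gabber theorem in the equal characteristic $p>0$ case}, Tohoku Math. J. (2) \textbf{70} (2018), 377--389.

\bibitem{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{NS} J. Novacoski and M. Spivakovsky, \emph{Reduction of local uniformization to the rank one case}, in: Valuation theory in interaction, Eur. Math. Soc., 2014, 404--431.

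\bibitem{Po} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem{Sp} M. Spivakovsky, \emph{A solution to Hironaka's polyhedra game}, in: Arithmetic and geometry II, Progr. Math. \textbf{36}, Birkh\"auser, 1983, 419--432.

\bibitem{Te} M. Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem{Wh} H. Whitney, \emph{Local properties of analytic varieties}, in: Differential and combinatorial topology, Princeton University Press, 1965, 205--244.

\bibitem{Za} O. Zariski, \emph{Local uniformization on algebraic varieties}, Ann. of Math. (2) \textbf{41} (1940), 852--896.

\end{thebibliography}

\end{document}
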